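# The Alexander–Orbach conjecture fails for critical long-range percolation on ℤ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Join $x,y\in\mathbb Z$ independently with probability $1-\exp(-\beta|x-y|^{-1-\alpha})$, with $\beta$ at the percolation threshold. We prove that for all $\alpha<1$ sufficiently close to $1$, simple random walk on the incipient infinite cluster has lower spectral dimension at least $10/7$. The Alexander–Orbach value $4/3$ therefore fails for a standard translation-invariant Bernoulli percolation model.

## 1. Introduction

Alexander and Orbach [3] conjectured that random walk on the incipient infinite cluster (IIC) of critical percolation has spectral dimension $4/3$, independently of the dimension. This means that its return probabilities satisfy $\mathsf p_{2t}(0,0)=t^{-2/3+o(1)}$.

**Previous results.** Kozma and Nachmias [20] proved the conjecture in the mean-field regime, which includes $\mathbb Z^d$ for $d\ge11$ [12]. See [15] for spread-out long-range models with $d>3\min(\alpha,2)$.

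Below the upper critical dimension, the conjecture has been expected to fail since 1984 [14, 21]. In the plane, the walk now has a scaling limit [9], but the conjecture remains open.

Hambly and Kumagai [13] therefore studied the exactly renormalisable diamond lattice, with modified edge resistances. Neroli [22] proved that the resistance exponent for unit resistances exists there. In [23], Neroli showed that the spectral dimensions of critical clusters on such hierarchical lattices are dense in $(1,2)$. These lattices are not transitive, and the proofs rest on an exact recursion. To my knowledge, the conjecture has not been disproved for any translation-invariant Bernoulli model on $\mathbb Z^d$.

**New results.** Let $0<\alpha<1$ and $J_{uv}=\beta|u-v|^{-1-\alpha}$. Each edge $uv$, for distinct $u,v\in\mathbb Z$, is open independently with probability $p_{uv}=1-e^{-J_{uv}}$. Write $K_v$ for the cluster of $v$, $K=K_0$, and $\beta_c$ for the threshold. This model is below its upper critical dimension when $1/3<\alpha<1$, and Hutchcroft [17, 18] determined its two-point and volume exponents there.

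An *IIC measure* is any subsequential weak limit of either

- $\mathbb P_{\beta_c}(\,\cdot\mid |K|\ge n)$ as $n\to\infty$, or
- $\mathbb P_\beta$ biased by $|K|$, as $\beta\uparrow\beta_c$.

**Theorem 1.** There is $\alpha_0<1$ such that the following holds for every $\alpha\in(\alpha_0,1)$ and every IIC measure. Almost surely, $K$ is infinite and locally finite, and $\mathsf p_{2t}(0,0)\le t^{-5/7}$ for all large $t$. In particular,
$$\liminf_{t\to\infty}\frac{-2\log \mathsf p_{2t}(0,0)}{\log t}\ge\frac{10}7>\frac43 .$$

A *cluster of* a set $W$ is a component of the open subgraph induced on $W$. Open edges have unit resistance. Theorem 1 follows from this estimate.

**Theorem 2.** There are $\alpha_0<1$ and an integer $M\ge2$ such that the following holds for $\alpha\in(\alpha_0,1)$, $\beta=\beta_c$ and all large $N=M^k$. With probability at least $1-N^{-10}$, every cluster of $[0,N)$ has effective-resistance diameter at most $N^{0.3991}$.

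We do not compute $\alpha_0$, prove that the spectral dimension exists, or treat nearest-neighbour models.

**Idea of the proof.** Kosterlitz's renormalisation picture [19] suggests that, for $\alpha$ near $1$, large critical clusters resemble inverse-square percolation at the Aizenman–Newman coupling $1$. Section 2 shows that this network has resistance exponent below $0.4$, whereas the Alexander–Orbach value would require $1/2$. Sections 3–5 establish the picture at most scales. Section 6 combines the scales.

**Quoted results.** Besides the Harris and BK inequalities and standard electrical network theory, we use the following.

- **(Q1)** [24] Fix $(q_j)_{j\ge2}$ with $\lim j^2q_j>1$. If edges of length $j$ in $\mathbb Z$ are open independently with probability $q_j$, there is an infinite cluster once $q_1$ is close enough to $1$.
- **(Q2)** [6] For $\alpha<1$ there is no infinite cluster at $\beta_c$.
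- **(Q3)** [11] $\mathbb E_\beta|K|$ is finite for $\beta<\beta_c$ and diverges as $\beta\uparrow\beta_c$. At $\beta_c$, every finite $S\ni0$ satisfies $\sum_{u\in S,v\notin S}\mathbb P(0\leftrightarrow u\text{ in }S)\,p_{uv}\ge1$.
- **(Q4)** [16, Theorem 2.2] For finite $I$, let $\mu_I$ be the least integer $\mu$ with $\mathbb P(\max_x|K_x\cap I|\ge\mu)\le e^{-1}$. With universal constants, for all $\lambda\ge1$,
$$\mathbb P(|K_x\cap I|\ge\lambda\mu_I)\le Ce^{-c\lambda}\,\mathbb P(|K_x\cap I|\ge\mu_I).$$

## 2. The inverse-square network

Let $\mathcal H$ be the random graph on $\mathbb Z$ that contains all nearest-neighbour edges, and each edge of length $r\ge1000$ independently with probability $0.99/r^2$. Ding, Fan and Huang [7] proved the existence of a resistance exponent for inverse-square networks of this kind; see also [8]. We need an explicit bound.

The *cost* of a random path $\gamma$ in a fixed graph is $\sum_v\mathbf P(v\in\gamma)^2$.

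**Proposition 3.** For every $A$ and all large $M$, the following holds with probability at least $1-M^{-A}$. Any $x<y$ in $[0,M]$ are joined by a random path in $\mathcal H\cap[x,y]$ of cost at most $M^{0.398}$.

*Proof.* Put $\delta=0.395$.

**Step 1: an integral.** Let $\psi(k)=\int_0^1(1-\cos kt)\,t^{-2-\delta}dt$. We claim that
$$\mathcal I:=\frac1\pi\int_0^\infty\frac{1-\cos k}{\psi(k)}\,dk\le(1-\delta)\Big(1+\frac1{4\delta}\Big)<0.988. \tag{1}$$

The function
$$g(x)=\frac{1-\cos\sqrt x}{x}=\frac12\prod_{j\ge1}\Big(1-\frac x{4\pi^2j^2}\Big)^2$$
is decreasing and convex on $[0,4\pi^2]$, since each factor is nonnegative, decreasing and convex. The density $(1-\delta)t^{-\delta}$ on $[0,1]$ has second moment $(1-\delta)/(3-\delta)<1/4$. For $k\le2\pi$, Jensen's inequality therefore gives
$$(1-\delta)\psi(k)\ge k^2g(k^2/4)=8\sin^2(k/4).$$
The integrand in (1) is thus at most $(1-\delta)\cos^2(k/4)$ on $[0,2\pi]$, and this range contributes at most $1-\delta$ to $\mathcal I$.

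For $k\ge2\pi$, scaling gives $\psi(k)\ge(k/2\pi)^{1+\delta}\psi(2\pi)$, and $\psi(2\pi)\ge8/(1-\delta)$. Also $\int_{2\pi}^\infty k^{-1-\delta}\cos k\,dk\ge0$, by integration by parts. So this range contributes at most $(1-\delta)/(4\delta)$, proving (1).

**Step 2: comparison with a deterministic network.** This step is a rigorous one-sided version of the effective-medium approximation.

Let $\mathcal H_r$ consist of the edges of $\mathcal H$ shorter than $r$. Let $\mathcal D_r$ give conductance $c_t=a t^{-2-\delta}$ to every edge of length $t<r$, where $a\le1$ is chosen below. By Fourier transform,
$$\mathcal R_{\mathcal D_r}(0,r)=\frac1\pi\int_0^\pi\frac{1-\cos rk}{\sum_{t<r}c_t(1-\cos tk)}\,dk=a^{-1}r^\delta\,\mathcal I_r,\qquad \mathcal I_r\to\mathcal I .$$
Indeed, after substituting $k/r$ for $k$, the normalised denominator is a Riemann sum for $\psi(k)$. It is at least $c\min(k^2,k^{1+\delta})$ for $k\le\pi r$, so dominated convergence applies. Hence there is $r_1\ge1000$, independent of $a$, such that
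$$c_r\big(1+\mathcal R_{\mathcal D_r}(0,r)\big)\le0.99/r^2\qquad(r\ge r_1). \tag{2}$$

For finitely supported $f$ of sum zero, let $\mathcal Q(f)$ be the infimum of the energies of finitely supported flows with divergence $f$. This is a quadratic form. Write $b=\mathbf 1_u-\mathbf 1_v$. Adding an edge $uv$ of conductance $c$ changes $\mathcal Q(f)$ to
$$\min_{t\in\mathbb R}\big[\mathcal Q(f-tb)+t^2/c\big]=\mathcal Q(f)-\frac{\mathcal Q(f,b)^2}{1/c+\mathcal Q(b)}. \tag{3}$$

Suppose a random network satisfies $\mathbb E\mathcal Q\le\bar{\mathcal Q}$, where $\bar{\mathcal Q}$ is the form of a deterministic network. Add a unit edge $uv$ independently with probability $p$. The expectation of a minimum is at most the minimum of the expectations, so the new expected form is at most
$$\bar{\mathcal Q}(f)-\frac{p\,\bar{\mathcal Q}(f,b)^2}{1+\bar{\mathcal Q}(b)}.$$
By (3), the domination persists if we add any conductance $c\le p/(1+\bar{\mathcal Q}(b))$ at $uv$ to the deterministic network.

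Choose $a$ with $\sum_{t<r_1}c_tt^2\le1$. Then the Dirichlet form of $\mathcal D_{r_1}$ is at most the nearest-neighbour one, so $\mathcal Q_{\mathcal H_{r_1}}\le\mathcal Q_{\mathcal D_{r_1}}$. Add the longer edges one at a time, length by length, taking a monotone limit at each length. By (2), $\mathbb E\mathcal Q_{\mathcal H_r}\le\mathcal Q_{\mathcal D_r}$ for all $r\ge r_1$. In particular,
$$\mathbb E\,\mathcal R_{\mathcal H_r}(0,r)\le Cr^\delta.$$

**Step 3: localisation.** Call a half-integer a *cut* if the only edge of $\mathcal H_r$ passing over it is the nearest-neighbour edge. Multiplying edge probabilities shows that a given half-integer is a cut with probability $\asymp r^{-0.99}$. Two half-integers at distance $1\le d\le r$ are both cuts with probability at most $C(rd)^{-0.99}$. By the second moment method, an interval of length $r$ contains a cut with probability at least $c$.

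Put $\eta=0.001$. Cuts in intervals more than $r$ apart are independent. So, except with probability $Ce^{-cr^\eta}$, there is a cut within $r^{1+\eta}$ of $[0,r]$ on each side. Edges beyond these cuts do not affect the resistance from $0$ to $r$, which in any case is at most $r$. The bound $Cr^\delta$ therefore holds using only edges within distance $r^{1+\eta}$ of $[0,r]$.

Let $X_n$ be the resistance from $0$ to $n$ in $\mathcal H\cap[0,n]$. Partition $[0,n]$ into intervals, so that one at distance $d$ from the boundary has length comparable to, and at most, $\max(1,d^{1/(1+\eta)})$. The triangle inequality gives
$$\mathbb EX_n\le C\sum_{d=1}^n d^{-(1-\delta)/(1+\eta)}\le Cn^{0.396}.$$

**Step 4: moments** (compare [5, 8]). The variable $X_{2n}$ is at most a sum of two independent copies of $X_n$. By the inequalities of Hölder and Young, for every integer $p\ge5$,
$$\mathbb EX_{2n}^p\le2\,\mathbb EX_n^p+C_p(\mathbb EX_n^p)^{1-1/p}\,\mathbb EX_n\le3\,\mathbb EX_n^p+C_p'(\mathbb EX_n)^p.$$
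Since $2^{0.396p}>3$, we get $\|X_n\|_p\le C_pn^{0.396}$ for dyadic $n$. Binary expansion extends this to all $n$.

Thus, with probability at least $1-M^{-A}$, all pairs $x<y$ in $[0,M]$ have resistance at most $M^{0.397}$ inside $[x,y]$, and all degrees in $[0,M]$ are at most $M^{0.0005}$. The unit current from $x$ to $y$ is acyclic, so it is the mean of a random path. By Cauchy–Schwarz, this path has cost at most $2M^{0.0005}M^{0.397}\le M^{0.398}$. ∎

## 3. A priori estimates

Put $\varepsilon=1-\alpha$, which is always small. From now on, $c$ and $C$ are absolute constants, and $o(1)$ refers to $\varepsilon\to0$, uniformly in the spatial scale. Set
$$\Lambda=\log^2(1/\varepsilon),\qquad Q=e^\Lambda,\qquad L=\varepsilon^{-10}.$$
We often use that $\varepsilon^{-C}=Q^{o(1)}$ and $Q^{C\varepsilon}=1+o(\sqrt\varepsilon)$.

Write $\tau(u,v)=\mathbb P(u\leftrightarrow v)$ and $\langle u\rangle=1+|u|$. An edge with endpoints $u<v$ is *over* $z$ if $u<z\le v$. For real $n\ge1$ define
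$$m(n)=n^{1-\varepsilon/2},\qquad\theta(n)=\mathbb P(|K|\ge m(n)),\qquad\kappa(n)=\beta n^\varepsilon\theta(n)^2 .$$
The quantity $\kappa(n)$ is the effective inverse-square coupling at scale $n$.

By path counting and (Q1), there are absolute constants with $\beta_-<\beta_c\le\beta_+$ and $\mathbb E_{\beta_-}|K|\le2$. Put $\kappa_0=10+10\beta_+$. We work under the hypothesis
$$\beta\in[\beta_-,\beta_c]\quad\text{and}\quad\kappa(n)\le\kappa_0\ \text{ for all }n\ge1. \tag{H}$$
Corollary 10 will show that (H) holds at $\beta_c$.

We repeatedly cut paths at a random radius. If $\rho$ is uniform on $[0,r]$, a given edge $uv$ leaves $[w-\rho,w+\rho]$ with probability at most $\min(1,|u-v|/r)$. Accordingly, set
$$J^r_{uv}=J_{uv}\min(1,|u-v|/r),\qquad\text{so that}\qquad\sum_vJ^r_{uv}\le C\varepsilon^{-1}r^{-\alpha}.$$

The next lemma follows arguments of Hutchcroft [16, 17], keeping track of $\varepsilon$.

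**Lemma 4.** Assume (H).

(a) $\mathbb E[|K|\wedge m(n)]\le Cn^\alpha$. If $|I|\le n$, then $\mathbb E|K_x\cap I|\le Cn^\alpha$ and $\mathbb E|K_x\cap I|^2\le Cn^\alpha m(n)$.

(b) $\tau(u,v)\le C\varepsilon^{-2}\langle u-v\rangle^{-\varepsilon}$.

(c) If $\beta=\beta_c$, then $\kappa(n)\ge\varepsilon^5$ for all $n$.

*Proof.* (a) Let $\varepsilon'=\varepsilon/(2-\varepsilon)$, so that $m(n)^{1-\varepsilon'}=n^\alpha$ and $m(n)^{1+\varepsilon'}=n$. By (H), $\mathbb P(|K|\ge t)\le Ct^{-\varepsilon'}$, which gives the first bound. Markov's inequality gives $\mathbb P(\max_x|K_x\cap I|\ge t)\le Cnt^{-1-\varepsilon'}$, so $\mu_I\le Cm(n)$. By (Q4),
$$\mathbb P(|K_x\cap I|\ge t)\le Ct^{-\varepsilon'}e^{-ct/m(n)}.$$
Summation gives the other two bounds.

(b) Let $T(r)=\sup_{|x|\ge r}\tau(0,x)$. For $|x|\ge4r$, cutting at a random radius and using BK gives
$$\tau(0,x)\le\sum_{|u|\le r}\sum_v\tau(0,u)J^r_{uv}\tau(v,x).$$
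Let $\lambda=\exp(-\varepsilon^{-2})$. By (a), edges of length at most $\lambda r$ contribute at most $C\varepsilon^{-1}\lambda^\varepsilon T(r)\le T(r)/2$. Edges of length in $(t,2t]$ contribute at most $Cr^\alpha\min(1/t,1/r)$. Summing over dyadic $t\ge\lambda r$ gives
$$T(4r)\le T(r)/2+C\varepsilon^{-2}r^{-\varepsilon},$$
and iteration proves (b).

(c) Let $r=n\varepsilon^{-2}$. Averaging (Q3) over $S=[-\rho,\rho]$ gives $\mathbb E|K\cap[-r,r]|\ge c\varepsilon r^\alpha$. By (a), the event $|K|<m(n)$ contributes less than half of this bound. Cauchy–Schwarz and (a) then give $\theta(n)\ge c\varepsilon^2r^\alpha/m(r)\ge c\varepsilon^2n^{-\varepsilon/2}$. ∎

We need BK in the presence of a decreasing event. All increasing events below have finite witnesses, and $\circ$ denotes disjoint occurrence.

**Lemma 5.** Let $A,B$ be increasing, and let $D$ be decreasing and determined by finitely many bits. Then $\mathbb P(D\cap(A\circ B))\le\mathbb P(D\cap A)\,\mathbb P(B)$.

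*Proof.* We adapt the usual proof of BK. By approximation there are finitely many bits. Let $\omega'$ be an independent copy of $\omega$, and process the bits one at a time. Once $e$ is processed, the witness of $B$ reads $e$ from $\omega'$ and may share $e$ with the witness of $A$. The events $A$ and $D$ always read $\omega$.

It suffices to show that processing $e$ does not decrease the probability. Fix all other bits. Let $p=\mathbb P(\omega_e=1)$, and let $d_1\le d_0$ be the values of $\mathbf 1_D$ when $\omega_e=1,0$. If some admissible pair of witnesses avoids $e$, nothing changes. Otherwise the probability beforehand is either $0$, or it is $pd_1$ and some admissible pair uses $e$ exactly once. Whichever witness uses it, the probability afterwards is at least $pd_1$. ∎

For $s\ge Q$, an *$s$-core* is a connected open subgraph with at least $m(s/Q)$ vertices and Euclidean diameter at most $s$. A vertex is *$s$-heavy* if it lies in an $s$-core, and *$s$-light* otherwise. The next lemma shows that passing through a light vertex costs a factor $Q^{-1/2}$.

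**Lemma 6.** Assume (H). Let $U=[w-s/2,w+s/2]$, let $D$ be as in Lemma 5, and put
$$\pi(y)=\sum_{u\in U}\mathbb P(D,\ w\text{ is $s$-light},\ w\leftrightarrow u\text{ in }U)\,J^{s/2}_{uy}.$$
Then
$$\sum_y\pi(y)\le Q^{-1/2}\,\mathbb P(D),\qquad\sum_y\pi(y)\tau(y,w')\le Q^{-1/2}|w-w'|^{-\varepsilon}\quad\text{if }|w-w'|\ge s. \tag{4}$$

Given increasing events $B_y$, let $E$ be the following event: some self-avoiding open path from $w$ leaves $U$, and for each of its vertices $y$, the event $B_y$ occurs off the segment from $w$ to $y$. Then
$$\mathbb P(D,\ w\text{ is $s$-light},\ E)\le\sum_y\pi(y)\,\mathbb P(B_y).$$

*Proof.* For the last claim, cut the path at its first exit from $[w-\rho,w+\rho]$, with $\rho$ uniform on $[0,s/2]$. Lightness is decreasing, so Lemma 5 and BK apply.

If $w$ is light, its cluster in $U$ has fewer than $m(s/Q)$ vertices. By Harris's inequality, the probabilities in the definition of $\pi$ therefore sum to at most
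$$\mathbb E\big[\mathbf 1_D\,(|K_w|\wedge m(s/Q))\big]\le C(s/Q)^\alpha\,\mathbb P(D).$$
This gives the first bound in (4). For the second, also use Lemma 4(b) and
$$\sum_yJ^{s/2}_{uy}\langle y-w'\rangle^{-\varepsilon}\le C\varepsilon^{-1}s^{-\alpha}|w-w'|^{-\varepsilon}.$$
The last inequality follows by splitting the sum according to whether $|y-w'|\le|u-w'|/2$. ∎

## 4. A local giant cluster at flat scales

Assume (H). Call an integer $n\ge Q^{200}$ *flat* if
$$\theta(n/Q^{100})\le(1+\sqrt\varepsilon)\,\theta(nQ^{100})\qquad\text{and}\qquad\kappa(n)\ge\varepsilon^5 .$$
At a flat scale $n$, put $\theta=\theta(n)$, $s=n/Q^{30}$ and $\ell=n/Q^{10}$. We use the following terms.

- A vertex is *marked* if it is $s$-heavy. An edge, open or not, is marked if both its endpoints are. Marks depend only on edges of length at most $s$.
- A set is *regular* if every interval $I$ in it with $|I|\ge\ell$ contains $(1\pm\varepsilon^{1/3})\theta|I|$ marked vertices.
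- Each vertex is independently a *ghost* with probability $1/m(nQ^{50})$. A vertex *escapes* if it is connected to a ghost at distance more than $Qn$ from it.

**Lemma 7.** Let $n$ be flat.

(a) A vertex is connected to a ghost with probability at most $Cn^{-\varepsilon/2}$. For $s\le t\le n$, the events "$v$ is $t$-heavy" and "$v$ escapes" have probability $(1+O(\sqrt\varepsilon))\theta$. Their symmetric difference has probability $O(\sqrt\varepsilon)\theta$.

(b) A given set of diameter at most $Qn$ is regular with probability at least $1-1/Q$.

*Proof.* (a) The first claim follows from Lemma 4(a). By the same lemma, $v$ is connected to a ghost within distance $Qn$ with probability at most $\theta/Q$. So $v$ escapes with probability at least
$$(1-e^{-Q})\,\theta(nQ^{100})-\theta/Q\ge(1-2\sqrt\varepsilon)\theta.$$
It is $t$-heavy with probability at most $\theta(t/Q)\le(1+\sqrt\varepsilon)\theta$. By Lemma 6, it is $t$-light and escapes with probability at most $CQ^{-1/2}n^{-\varepsilon/2}\le\sqrt\varepsilon\,\theta$. These three bounds give the remaining claims.

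(b) Marks at distance more than $2s$ are independent. By BK, $\mathbb P(u,v\text{ marked})\le\tau(u,v)+2\theta^2$. So the number of marks in a cell of length $\sqrt\varepsilon\,\ell$ has variance at most $Q^{o(1)}\ell s\theta^2$. By Chebyshev's inequality, its relative deviation exceeds $\sqrt\varepsilon$ with probability at most $Q^{-20+o(1)}$. There are $Q^{11+o(1)}$ cells to consider. ∎

**Proposition 8.** Let $n$ be flat with $\kappa(n)\ge1/2$, and let $W$ be an interval with $n\le|W|\le21n$. Let $G$ be the cluster of $W$ with the most marked vertices. The following hold with probability $1-o(1)$.

(a) $G$ contains all but $o(n\theta)$ of the marked vertices of $W$.

(b) Suppose $W=[-10n,10n]$. Let $uv$ be any open marked edge over $0$ of length at most $20n$. If $|u|\le n$ and $u$ is $n$-heavy, then $u\in G$.

*Proof.* Clusters in this proof are clusters of $W$. We restrict all probabilities and expectations to the event that the $2Ln$-neighbourhood of $W$ is regular. This event depends only on edges of length at most $s$.

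For lengths between $s$ and $Qn$ we have $J_{uv}\asymp(\theta|u-v|)^{-2}$. So for $u\in W$ and $t\ge\ell$,
$$\sum_{v\text{ marked},\ t<|v-u|\le Ln}J_{uv}\le\frac C{t\theta}. \tag{5}$$

Let $S(\sigma)\,n\theta$ be the expected number of marked vertices in clusters of size less than $\sigma n\theta$. Call a cluster *big* if its size is at least $\sigma_0n\theta$, where $\sigma_0=Q^{-2}$. An $(n/\sqrt Q)$-heavy vertex at distance at least $n/\sqrt Q$ from the ends of $W$ lies in a big cluster. So Lemma 7(a) gives $S(\sigma_0)\le C\sqrt\varepsilon$.

**Step 1: a two-cluster bound.** This is a variant of the Aizenman–Kesten–Newman argument [1], applied only to marked edges.

For $\ell\le t\le5n$, a *$t$-pair* is a marked edge in $W$ with length in $[t,2t]$. Let $\phi(t)\,nt\theta^2$ be the expected number of $t$-pairs whose endpoints are in different clusters. Define $\phi(t,\sigma)$ in the same way, requiring also that both clusters have size at least $\sigma n\theta$. We claim that
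$$\phi(t,\sigma)\le C\sigma^{-1}\sqrt{t/n},\qquad\phi(t)\le CS(\sigma)+C\sigma^{-1}\sqrt{t/n}. \tag{6}$$

Condition on all edges other than the $t$-pairs, and let $Y$ count the open $t$-pairs. Let $F$ be the sum of $\min(1,|H|/\sigma n\theta)$ over clusters $H$ that contain a marked vertex. Opening a $t$-pair cannot increase $F$. It decreases $F$ by $1$ if it merges two clusters of size at least $\sigma n\theta$. Hence, conditionally,
$$\sum_{t\text{-pairs }e}p_e\,\mathbb P(\text{the ends of $e$ are in two such clusters})\le-\operatorname{Cov}(F,Y)\le\sqrt{\mathbb EF^2\cdot\operatorname{Var}Y}.$$
Here $\operatorname{Var}Y\le Cn/t$. Also, $F\sigma n\theta$ is at most the number of $v\in W$ with $|K_v|\ge m(s/Q)$. So BK and Lemma 4(a) give the unconditional bound $\mathbb EF^2\le C\sigma^{-2}$. As $p_e\asymp(t\theta)^{-2}$, the first bound in (6) follows. The second then follows by regularity.

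**Step 2: only one big cluster passes a typical point.** Let $\ell\le t\le n$ and $\eta\le1$. Choose $z$ uniformly from an interval of length $\eta n$ whose $5t$-neighbourhood lies in $W$. Choose a marked vertex $\zeta\in[z+3\ell,z+4\ell]$ uniformly, and let $H_z$ be its cluster. We claim that
$$\mathbb P\left(\begin{array}{c}\text{an open marked edge over $z$ of length $\le t$}\\ \text{lies in a big cluster other than }H_z\end{array}\right)\le\frac C\eta\big(\sqrt\varepsilon+\Phi(t)\big). \tag{7}$$
Here $\Phi(\ell)=0$, and $\Phi(t)=\sum_{i\ge0:\,2^i\ell\le5t}\phi(2^i\ell)$ for $t>\ell$.

Each marked vertex equals $\zeta$ with probability at most $C/(\eta n\theta)$. So $H_z$ is big except with probability $C\sqrt\varepsilon/\eta$. By Markov's inequality, except with probability $C\Lambda/Q$, each $[z-r,z+r]$ with $s\le r\le\ell$ contains at most $Qr\theta$ marks. Assume both events, and distinguish three lengths for the offending edge.

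*Length at most $s$.* A core of one endpoint supplies at least $cs\theta/Q$ marked vertices within $2s$ of $z$. They lie in a big cluster other than $H_z$.

*Length in $(s,\ell]$.* Close the edge $uv$, at a cost $p_{uv}/(1-p_{uv})\le CJ_{uv}$. This changes neither the marks nor $H_z$. One endpoint, say $u$, remains in a cluster of size at least $\sigma_0n\theta/2$. The sum of $J_{uv}$ over the possible $v$ is at most $CQ/(\theta(s+|u-z|))$.

These two cases together have probability at most
$$\mathbb E\sum_{u\text{ marked},\,|u-z|\le\ell}\frac{CQ}{\theta(s+|u-z|)}\,\mathbf 1\{u,\zeta\text{ are in different clusters of size}\ge\sigma_0n\theta/2\}.$$
Averaging over $z$ and $\zeta$ bounds this by
$$C\eta^{-1}Q\Lambda\big[\phi(2\ell,\sigma_0/2)+\phi(4\ell,\sigma_0/2)\big]\le C\eta^{-1}\Lambda Q^{-2}.$$

*Length in $(\ell,t]$.* Close the edge again. Its left endpoint $u$ stays outside $H_z$. By (5), the sum of $J_{uv}$ over right endpoints is at most $C/(\theta|u-\zeta|)$. Averaging gives $C\Phi(t)/\eta$. This proves (7).

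**Step 3: marked vertices leave by short marked edges.** Let $V\subset W$ be an interval, and let $\ell\le t\le n$. Call a marked $v\in V$ *trapped* if it is not connected within $V$ to an open marked edge of length at most $t$ that leaves $V$. We claim that
$$\mathbb E\,\#\{\text{trapped vertices}\}\le C\sqrt\varepsilon\,(n/t)^C\,n\theta. \tag{8}$$

Let $\mathcal N$ be the event that all marked edges leaving $V$ with length in $(t,Ln]$ are closed. Being trapped does not depend on these edges. Given all other edges, (5) shows that $\mathcal N$ has probability at least $c(t/n)^C$. It therefore suffices to bound the expected number of trapped vertices on $\mathcal N$ by $C\sqrt\varepsilon\,n\theta$.

Lemma 7(a) handles vertices that do not escape. Suppose $v$ is trapped and escapes, and $\mathcal N$ holds. Let $uw$ be the first edge by which its escape path leaves $V$. This edge is longer than $Ln$ or has an unmarked endpoint.

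We use BK with the following bounds:

- $\sum_{v\in V}\tau(v,u)\le Cn^\alpha$;
- the sum of $J_{uw}$ over edges leaving $V$ is at most $C\varepsilon^{-1}n^\varepsilon$, and at most $CL^{-\alpha}n^\varepsilon$ for those longer than $Ln$;
- the connection to a ghost has probability at most $C\theta$.

Edges longer than $Ln$ thus contribute at most $CL^{-\alpha}n\theta$. If $w$ is unmarked, Lemma 6 along the path from $w$ gives a contribution of at most $C\varepsilon^{-1}Q^{-1/2}n\theta$. If $u$ is unmarked, apply Lemma 6 backwards from $u$ to get the same bound when $|v-u|>s$. When $|v-u|\le s$, use instead $\sum_{|v-u|\le s}\tau(v,u)\le Cs^\alpha$. This proves (8).

**Step 4: two clusters contain almost all marks.** Take $V=[z,z')$, where $z,z'$ are uniform in intervals of length $\eta n$ at distance $\eta n$ from the two ends of $W$.

First let $\eta=\varepsilon^{1/4}$. Use (8) with $t=n$ and (7) with $t=\ell$. All but an expected $C\varepsilon^{1/4}n\theta$ marked vertices then lie in $H_z$, in $H_{z'}$, or in the cluster of the inner endpoint of an open marked edge leaving $V$ with length in $(\ell,n]$. The expected number of such edges is at most $C\Lambda$. Hence
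$$S(\sigma)\le C\varepsilon^{1/4}+C\Lambda\sigma.$$
Taking $\sigma=(t/n)^{1/4}$ in (6) gives $\phi(t)\le C\varepsilon^{1/4}+C\Lambda(t/n)^{1/4}$. So $\Phi(n\Lambda^{-20})\le C\Lambda^{-4}$.

Now let $\eta=\Lambda^{-2}$, and use both (7) and (8) with $t=n\Lambda^{-20}$. All but an expected $C\Lambda^{-2}n\theta$ marked vertices lie in $H_z\cup H_{z'}$. In particular $S(\sigma)\le2\sigma+C\Lambda^{-2}$, and (6) gives
$$\Phi(\lambda n)\le C\lambda^{1/4}+C/\Lambda\qquad\text{for fixed }\lambda\in(0,1). \tag{9}$$

**Step 5: proof of (a).** Fix a large $T$. Obtain $\omega^-$ by closing all marked edges in $W$ longer than $n/T$. Given $\omega^-$, these edges were already all closed with probability at least $e^{-CT}$. So by Step 4, with probability $1-o(1)$, two clusters of $\omega^-$ contain all but $o(n\theta)$ marked vertices.

Suppose each of the two holds at least a fixed fraction $\eta$ of the marks. Let $b=\lceil100/\eta^2\rceil$, and consider any $r=|W|/b^i$ with $r/b>n/T$. Sliding an interval of length $r$ through $W$, we find a position where both clusters have at least $\eta r\theta/3$ marked vertices.

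By regularity, at least $c\eta^2(r\theta)^2$ of the edges between these two sets have length in $(r/b,r]$. Their total $J$-weight is at least $c\eta^2$. These length ranges are disjoint for different $i$. So restoring the deleted edges fails to join the two clusters with probability at most $C\exp(-c\eta^2\log_bT)$. Let $\varepsilon\to0$, then $T\to\infty$, then $\eta\to0$.

**Step 6: proof of (b).** Fix a small $\lambda$. Apply (7), (9) and (a) to $W'=[-8n,8n]$, with $z$ uniform in $[0,n)$. Except with probability $C\lambda^{1/4}+o(1)$, the cluster $H_z$ is the giant of $W'$, and no other big cluster contains an open marked edge over $z$ of length at most $\lambda n$.

An $n$-heavy vertex within $n$ of $z$ lies in a big cluster of $W'$. Translate by $-z$. By (a), the giant of $W'-z\subset W$ is contained in $G$ with probability $1-o(1)$. This handles edges of length at most $\lambda n$.

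Closing a longer edge $uv$ with $u\notin G$ changes neither the marks nor $G$. By (a) and (5), such an edge exists with probability $o(1)/\lambda$. Finally let $\lambda\to0$. ∎

## 5. The effective coupling is close to 1 at most scales

**Lemma 9.** Under (H), every flat $n$ satisfies $\kappa(n)\le1+o(1)$.

*Proof.* Suppose $\kappa(n)\ge1+\eta$ for a fixed $\eta\in(0,1)$, and fix a large $T$. Call a block $[in,(i+1)n)$ *alive* if it has a cluster with at least $(1-1/T)\theta n/T$ vertices in each of its $T$ equal parts. Blocks are alive independently, with probability $1-o(1)$ by Proposition 8(a) and regularity.

Choose one such cluster in each live block, and condition on the interiors of the blocks. Chosen clusters $j$ blocks apart are joined independently, with probability at least
$$q_1=1-T^{-c},\qquad q_j=1-\exp\Big(-\frac{1+\eta/2}{(j+1)^2}\Big)\quad(j\ge2).$$
Thin the links so that these probabilities are exact.

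Consider a link $e$ and one of its two blocks. Condition on all other links and on the status of all other blocks. The conditional probability that this block is dead is at most
$$\frac{\mathbb P(\text{dead})}{\mathbb P(\text{alive})\prod_j(1-q_j)^2}=o(1).$$
So the links dominate independent percolation with parameters $(1-o(1))q_j$. For $T$ large and then $\varepsilon$ small, (Q1) gives an infinite cluster. This contradicts (Q2). ∎

**Corollary 10.** (H) holds at $\beta_c$.

*Proof.* The quantity $\sup_n\kappa(n)$ is the supremum, over integers $t\ge1$, of the continuous functions $\beta t^{2\varepsilon'}\mathbb P_\beta(|K|\ge t)^2$. By (Q3), these tend to zero as $t\to\infty$, locally uniformly in $\beta<\beta_c$. So the supremum is continuous and attained on $[\beta_-,\beta_c)$. It is less than $\kappa_0$ at $\beta_-$.

If (H) fails at $\beta_c$, then for some $\beta<\beta_c$ we have $\sup_n\kappa(n)=\kappa(n_*)=\kappa_0$. Necessarily $n_*\ge10^{1/\varepsilon}$. For $r\le n_*$,
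$$\theta(n_*)\le\theta(r)\le(n_*/r)^{\varepsilon/2}\theta(n_*).$$
So $n=\lfloor n_*/Q^{100}\rfloor$ is flat and $\kappa(n)\ge2$. Since (H) holds at this $\beta$, this contradicts Lemma 9. ∎

From now on $\beta=\beta_c$. Call $n$ *good* if it is flat and $\kappa(n)\ge0.995$.

**Proposition 11.** Fix a large integer $M$, and then a small $\varepsilon$. For large $k$, all but $Ck/\log M$ of the scales $M^j$, $0\le j<k$, are good.

*Proof.* By Lemma 4(c), $\log(1/\theta(n))\le\varepsilon\log n+C_\varepsilon$. Telescoping gives
$$\sum_{j<k:\ M^j\ge Q^{200}}\log\frac{\theta(M^j/Q^{100})}{\theta(M^jQ^{100})}\le C\Lambda\varepsilon k\log M+C_\varepsilon.$$
So for large $k$, only $o(1)k$ of the scales are not flat. To bound $\kappa$ from below, we adapt the cut argument of Aizenman and Newman [2], in the renormalised form of [10].

**Cuts.** For $n\ge Q$ and $W=y+[0,10n]$, let $\mathrm{Cut}(W)$ be the event that no open path in $y+[n,9n]$ joins an $n$-heavy vertex of $y+[n,3n]$ to an $n$-heavy vertex of $y+[7n,9n]$. This event is decreasing and depends only on edges in $W$. Let $\xi(n)>0$ be its probability.

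Let $B_v$ be an event of the form $\{|K_v|\ge m_0\}$ or $\{|K_v|\ge m_0\}\cup\{v\leftrightarrow\text{ghost}\}$, with probability $b\le Cn^{-\varepsilon/2}$. Call a self-avoiding open path from $v$ to $v'$ *anchored* if the path, $B_v$ and $B_{v'}$ have disjoint witnesses.

By BK, an edge $e$ lies on an anchored path with probability at most $p_eb^2$. So for a decreasing event $D$ and an edge set $F$, Harris's inequality gives
$$\mathbb P(D,\ \text{no edge of $F$ is on an anchored path})\ge\mathbb P(D)\prod_{e\in F}(1-p_eb^2). \tag{10}$$

Say that a path *creeps across* $W$ if a subpath goes from one side of $W$ to the other using only edges shorter than $n$. On $\mathrm{Cut}(W)$, such a subpath has an edge over $y+2n$ or $y+8n$ with both endpoints $n$-light. The possible edges have total $J$-weight at most $C\varepsilon^{-1}n^\varepsilon$. So if $D\subset\mathrm{Cut}(W)$ is as in Lemma 5, Lemma 6 gives
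$$\mathbb P(D,\ \text{an anchored path creeps across }W)\le C\varepsilon^{-1}n^\varepsilon b^2Q^{-1/2}\,\mathbb P(D)\le Q^{-1/3}\,\mathbb P(D). \tag{11}$$

**Cuts are rare at flat scales.** Let $n$ be flat. Take $m_0=m(s/Q)$ and include ghosts in $B_v$. Let
$$D=\mathrm{Cut}([-12n,-2n])\cap\mathrm{Cut}([2n,12n]),$$
and let $F$ consist of the edges of length at least $n$ with an endpoint in $[-12n,12n]$. Then $\sum_Fp_eb^2\le C$.

If a marked vertex of $[-n,n]$ escapes, its escape path is anchored after its last visit to that vertex's core. This anchored path uses an edge of $F$ or creeps across one of the two intervals. By (10) and (11), with probability at least $c\,\xi(n)^2$ no marked vertex of $[-n,n]$ escapes. By Lemma 7, this probability is at most $C\sqrt\varepsilon$. Hence $\xi(n)=o(1)$.

**Cuts multiply when $\kappa<1$.** Now let $n\ge Q$ be arbitrary, and put $\hat W=[0,10Mn]$. Take $m_0=m(Mn/Q)$, without ghosts, and put $\hat\kappa=\kappa(Mn/Q)$. Choose $\lfloor M/10\rfloor$ disjoint intervals $W_i$ of length $10n$ in $[4Mn,6Mn]$. Let $F_i$ consist of the edges in $\hat W$ of length at least $n$ whose span meets $W_i$. Then
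$$\sum_{e\in F_i}p_eb^2\le\beta b^2(10Mn)^\varepsilon\sum_{r=n}^{10Mn}\frac{r+11n}{r^2}\le\hat\kappa\log M+C.$$

If $\mathrm{Cut}(\hat W)$ fails, an anchored path in $\hat W$ joins a core in $[0,4Mn]$ to a core in $[6Mn,10Mn]$. This path uses an edge of $F_i$ or creeps across $W_i$. By (10) and (11),
$$\mathbb P\big(\mathrm{Cut}(W_i)\cap\mathrm{Cut}(\hat W)\big)\ge cM^{-\hat\kappa}\xi(n).$$
In particular, $\xi(Mn)\ge cM^{-\kappa_0}\xi(n)$ always.

If $n$ is flat, then $\xi(n)=o(1)$ and $\hat\kappa=\kappa(n)+o(1)$. The events $\mathrm{Cut}(W_i)$ are independent, so Bonferroni's inequality gives
$$\xi(Mn)\ge cM^{1-\hat\kappa}\xi(n)-M^2\xi(n)^2\ge c'M^{1-\kappa(n)}\xi(n).$$

Multiply these inequalities over $n=M^j$, and use $\xi\le1$. For large $k$ we obtain
$$\sum_{j<k:\ M^j\text{ flat}}\big(1-\kappa(M^j)\big)\le\frac{Ck}{\log M}.$$
By Lemma 9, every summand is at least $-o(1)$. Every flat scale that is not good contributes at least $0.005$. ∎

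## 6. Proof of Theorem 2

Put $\eta=10^{-4}$. We choose $M$ large, then $\varepsilon$ small, and then $N=M^k$ large.

### 6.1 Building a flow

A *$j$-block* is an interval $[iM^j,(i+1)M^j)\subset[0,N)$, and a *$j$-cluster* is a cluster of a $j$-block. Fix the configuration, and two vertices $x_0,x_1$ connected in $[0,N)$.

A *$j$-route* is a sequence of distinct $j$-clusters leading from $x_0$ to $x_1$, together with an open edge joining each cluster to the next. To *refine* a $(j+1)$-route, replace each of its clusters by a linked sequence of distinct $j$-clusters inside it, leading from the entry vertex to the exit vertex. Refinement keeps all existing edges, and can be done separately in each block. A $0$-route is a self-avoiding open path.

Consider a random refinement inside a $(j+1)$-block. Let $f_i$ be the probability that it visits the $i$th sub-block. Call the block *cheap* for the given route if some random refinement has $\sum_if_i^2\le M^{0.3985}$. Every random refinement has $\sum_if_i^2\le M$.

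Start from the trivial $k$-route and refine repeatedly. In each cheap block, use a random refinement that attains the bound. This produces a random path $\gamma$ from $x_0$ to $x_1$. Its mean is a unit flow, so Thomson's principle gives $\mathcal R(x_0,x_1)\le\sum_x\mathbf P(x\in\gamma)^2$.

For a route $\Gamma$ and a block $I$ of the same level, put $\mathcal E(\Gamma,I)=\sum_{x\in I}\mathbf P(x\in\gamma\mid\Gamma)^2$. By Cauchy–Schwarz,
$$\mathcal E(\Gamma,I)\le\sum_if_i^2\,\max_{\Gamma'}\mathcal E(\Gamma',I_i),$$
where the $I_i$ are the sub-blocks and $\Gamma'$ ranges over refinements of $\Gamma$. Iterating,
$$\mathcal R(x_0,x_1)\le M^{0.3985k+\nu}. \tag{12}$$
Here $\nu$ is the maximum, over points $x$ and sequences of successive refinements, of the number of levels at which the block containing $x$ is not cheap. It remains to show that $\nu\le6\eta k$ with high probability, simultaneously for all $x_0,x_1$.

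### 6.2 Obstructions to cheapness

Fix $x$ and a level $j<k$. Put $n=M^j$, and let $I$ be the $(j+1)$-block containing $x$. Marks are taken at scale $n$. Let $Z_j$ be the set of multiples of $n$ in $I$ at distance at least $50n$ from both $x$ and $I^c$. It consists of at most two *runs* of consecutive multiples.

For good $n$ and $z\in Z_j$, let $G_z$ be the giant cluster of $[z-10n,z+10n]$. Call $z$ *sound* if this interval is regular and both conclusions of Proposition 8, translated to $z$, hold. Soundness depends only on edges of length at most $20n$ lying within $30n$ of $z$. The giants of consecutive sound points intersect.

Define a *coarse graph* on each run. Consecutive points are adjacent. Points $z,z'$ with $|z-z'|\ge1000n$ are adjacent if an open edge joins $G_z\cap[z,z+n)$ to $G_{z'}\cap[z',z'+n)$.

Let $A_j=\{v:n/L\le|v-x|\le L^2n\}$. Call an edge $uv$ *skew* if $\langle u-x\rangle$ and $\langle v-x\rangle$ differ by a factor of at least $L$.

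Given a self-avoiding open path $\gamma$ in $[0,N)$, we define six obstructions at level $j$. Obstructions 2–6 are considered only for good $n$.

1. The scale $n$ is not good.
2. Some $z\in Z_j$ is not sound, or two points of a run are not joined by a random coarse path of cost at most $M^{0.398}$.
3. $A_j$ is not regular.
4. $A_j$ is regular, and for some sound $z\in Z_j$ there is an open marked edge $uv$ longer than $20n$ with $|u-z|\le n$, $u\notin G_z$ and $v\in A_j$.
5. The path $\gamma$ has a skew edge with an endpoint within $n$ of $Z_j$.
6. The path $\gamma$ has an edge $uv$ over some $z\in Z_j$, with $|u-z|\le n$ and $v\in A_j$, such that $u$ is $n$-light or $uv$ is not marked.

**Claim.** Suppose a sequence of refinements ends in $\gamma$, and no obstruction occurs at level $j$. Then $I$ is cheap for the $(j+1)$-route of that sequence.

*Proof.* Consider an edge $uv$ of $\gamma$ over $z\in Z_j$ with $|u-z|\le n$. It is not skew, so $v\in A_j$. Since obstruction 6 is absent, the edge is marked and $u$ is $n$-heavy. It follows that $u\in G_z$: by soundness if the length is at most $20n$, and by the absence of obstruction 4 otherwise.

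Let $\Gamma'$ be the $j$-route of the sequence. Its edges belong to $\gamma$ and join different $j$-blocks. If it has no edges, the claim is trivial. Call a sub-block $[z,z+n)$ *inner* if $z,z+n\in Z_j$. All but $C$ sub-blocks of $I$ are inner. By the first paragraph, every cluster of $\Gamma'$ in an inner sub-block meets $G_z\cup G_{z+n}$.

The giants of one run all lie in a single $(j+1)$-cluster. Take the first run whose inner sub-blocks $\Gamma'$ visits. Replace the part of $\Gamma'$ between its first and last such visits by a connection through the giants, following a random coarse path of cost at most $M^{0.398}$. Do the same for the other run on the rest of $\Gamma'$. Then erase loops of $j$-clusters.

The result is a random refinement. In $I$, it visits only $C$ deterministic sub-blocks and sub-blocks within $11n$ of the two coarse paths. So $\sum_if_i^2\le C+CM^{0.398}\le M^{0.3985}$. ∎

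### 6.3 Each obstruction is rare

By Proposition 11, obstruction 1 occurs at no more than $\eta k$ levels. For fixed $x$, we show that the same holds for each other obstruction, simultaneously for all $\gamma$, except with probability $N^{-20}$. Note that a vertex lies within $M^j$ of $Z_j$ for at most one $j$.

**Obstruction 2.** All points of $Z_j$ are sound with probability $1-o(1)$. Condition on the edges of length at most $20n$, and suppose all points are sound. Coarse edges of length $rn$, $r\ge1000$, are then present independently, with probability at least
$$1-\exp\big(-0.994/(r+1)^2\big)\ge0.99/r^2.$$
By Proposition 3, the obstruction has probability at most $2M^{-A}$, for $A$ as large as we wish.

The obstruction depends only on edges in $\{20n\le|v-x|\le Mn\}$, so different levels are independent. The probability of $\eta k$ occurrences is at most $4^kM^{-A\eta k}$.

**Obstruction 3.** This has probability at most $1/Q$, and depends only on edges in
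$$A_j^+=\{v:n/2L\le|v-x|\le2L^2n\}.$$
These sets are disjoint for levels at least $g=\lceil4\log L\rceil$ apart. The probability of $\eta k$ occurrences is therefore at most $2^kQ^{-\eta k/g}$. This suffices because $(\log Q)/g\to\infty$.

**Obstruction 4.** Call an edge *hidden* if, for some $j$, it is longer than $20M^j$ and has an endpoint within $M^{j+1}$ of $x$. Condition on all other edges.

At every good level, this determines soundness and the giants, since these use edges of length at most $20n$ at distance at least $20n$ from $x$. It also determines the marks in $A_j$, since a hidden edge inside $A_j^+$ is longer than $n/(ML)>s$.

The edges that could cause obstruction 4 are thus determined. They are hidden, so they are conditionally independent. By soundness and regularity, their total $J$-weight at each level is at most $M\cdot o(n\theta)\cdot C/(n\theta)=o(1)$. Each edge serves at most two levels. So $\eta k$ occurrences require at least $\eta k/2$ open edges, when the mean number is $o(1)k$. This has probability at most $(o(1))^{\eta k/2}$.

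**Obstruction 5.** Let $h(v)=\langle v-x\rangle^{-\varepsilon/2}$. Direct summation gives
$$\sum_{v:\ uv\text{ skew}}J_{uv}h(v)\le CL^{-1/2}\langle u-x\rangle^{-1+\varepsilon/2}$$
and
$$\sum_u\langle y-u\rangle^{-\varepsilon}\langle u-x\rangle^{-1+\varepsilon/2}\le C\varepsilon^{-1}h(y).$$
With Lemma 4(b), these give
$$\sum_{(u,v)\text{ skew}}\tau(y,u)J_{uv}h(v)\le C\varepsilon^{-3}L^{-1/2}h(y)\le\varepsilon h(y).$$
Apply BK along the path and iterate this bound. The probability that some self-avoiding open path in $[0,N)$ has $d$ skew edges is at most $CN^2\varepsilon^{d-1}$. Take $d=\lceil\eta k/2\rceil$.

**Obstruction 6.** Suppose it occurs at $\eta k$ levels. After possibly reversing $\gamma$, we can select $d=\lceil\eta k/2g\rceil$ of these levels, pairwise at least $g$ apart, at which the light vertex is the later endpoint of its edge.

List these edges in path order as $(y_i,w_i)$, with levels $j_i$ and scales $n_i=M^{j_i}$. Each $w_i$ is $s_i$-light for some $s_i\in\{n_i,\,n_i/Q^{30}\}$. The windows $[w_i-s_i,w_i+s_i]$ lie in the disjoint sets $A_{j_i}^+$. Moreover,
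$$|w_i-y_{i+1}|\ge\max\big(s_i,\ \max(n_i,n_{i+1})/2L\big).$$

For each $i<d$, cut the path after $w_i$ as in Lemma 6, using independent radii. Apply Lemma 5, with $D$ the event that these $w_i$ are all light and $A$ the intersection of the local connections. Since the windows are disjoint, $\mathbb P(D\cap A)$ factorises. By BK and (4), given edges and values $s_i$ occur with probability at most
$$\prod_{i\le d}J_{y_iw_i}\prod_{i<d}CQ^{-1/2}\max(n_i,n_{i+1})^{-\varepsilon}.$$

The possible edges at level $j_i$ have total weight at most $CM\varepsilon^{-1}n_i^\varepsilon$. Also,
$$\prod_{i\le d}n_i^\varepsilon\prod_{i<d}\max(n_i,n_{i+1})^{-\varepsilon}\le N^\varepsilon\prod_{i<d}M^{-\varepsilon|j_i-j_{i+1}|/2}.$$
The right side, summed over all sequences $(j_i)$, is at most $kN^\varepsilon(C/\varepsilon)^d$. The total probability is therefore at most $NQ^{-d/3}$. Again this suffices because $(\log Q)/g\to\infty$.

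Finally, take a union bound over $x\in[0,N)$. With probability at least $1-N^{-10}$, the Claim gives $\nu\le6\eta k$ for all $x_0,x_1$. By (12), Theorem 2 follows. ∎

## 7. Proof of Theorem 1

Fix $\alpha$ close to $1$; constants may now depend on it. By Corollary 10 and Lemma 4(c), $\mathbb P(|K|\ge t)\asymp t^{-\varepsilon'}$ for $t\ge1$, as was first proved in [18]. Let $\mathbb P_\infty$ be an IIC measure.

**Transfer to the IIC.** Let $I\ni0$ be a finite interval, and let $A$ be either $I$ or the cluster of $0$ in $I$. Reveal all edges meeting $A$, and let $Y$ count the open edges leaving $A$.

If $|K|\ge n\ge2|I|$, one of these $Y$ edges leads to a cluster of $A^c$ of size at least $n/2Y$. This has conditional probability at most $CY^2\,\mathbb P(|K|\ge n)$. Similarly, for $\beta<\beta_c$, the conditional mean of $|K|$ is at most $|I|+Y\,\mathbb E_\beta|K|$. So for either construction of the IIC, every cylinder event $E$ determined by the revealed edges satisfies
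$$\mathbb P_\infty(E)\le C\,\mathbb E[Y^2\mathbf 1_E]. \tag{13}$$

Taking $A=I$ gives $\mathbb P_\infty(E)\le C|I|^2\,\mathbb P(E)^{1/2}$. Applied to the presence of long edges at a vertex, this shows that all degrees are almost surely finite.

Let $K^N$ be the cluster of $0$ in an interval of $N=M^k$ points centred at $0$. By the same bound, Theorem 2 and Borel–Cantelli, $K^N$ almost surely has resistance diameter at most $N^{0.3991}$ for all large $k$.

**Volume.** Put $V=N^{0.999}$. For an integer $\rho\in[N/8,N/4]$, let $A_\rho\subset K^N$ be the cluster of $0$ in $[-\rho,\rho]$. Given $A_\rho$, the corresponding $Y$ is a sum of independent Bernoulli variables with mean at most
$$w_\rho=C\sum_{u\in A_\rho}(1+\rho-|u|)^{-\alpha}\le CN^\varepsilon.$$
So (13) gives
$$\mathbb P_\infty(|K^N|<V)\le CN^\varepsilon\,\mathbb E\big[w_\rho\mathbf 1\{|A_\rho|<V\}\big].$$
The sets $A_\rho$ are nested, so those of size less than $V$ have a union of size less than $V$. Hence $\sum_\rho w_\rho\mathbf 1\{|A_\rho|<V\}\le CVN^\varepsilon$. Averaging over $\rho$ gives
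$$\mathbb P_\infty(|K^N|<V)\le CN^{2\varepsilon-0.001}.$$
Almost surely, therefore, $|K^N|\ge N^{0.999}$ for all large $k$. In particular, $K$ is infinite.

**Heat kernel.** The last step is standard; see [4]. Let
$$f(y)=\frac{\mathsf p_{2t}(0,y)+\mathsf p_{2t+1}(0,y)}{2\deg y}.$$
By the spectral theorem and the bound $(1-\lambda^2)\lambda^{2t}\le1/t$ on $[-1,1]$, the Dirichlet energy of $f$ is at most $f(0)/t$. Since $\sum_yf(y)\deg y=1$, some $y\in K^N$ has $f(y)\le N^{-0.999}$. The resistance bound then gives
$$f(0)\le N^{-0.999}+\sqrt{N^{0.3991}f(0)/t},$$
and hence
$$f(0)\le2N^{-0.999}+N^{0.3991}/t .$$

Take the largest $N=M^k$ with $N^{1.3981}\le t$. Then, almost surely, for all large $t$,
$$\mathsf p_{2t}(0,0)\le C\deg(0)\,t^{-0.999/1.3981}.$$
Since $0.999/1.3981>5/7$, Theorem 1 follows. ∎
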